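\documentclass{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\HH}{\mathbb{H}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\p}{\mathfrak{p}}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\Or}{\mathrm{O}}

\begin{document}

\title{Systoles and first Betti numbers of hyperbolic manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For every $n\geq 4$, we construct closed orientable hyperbolic $n$-manifolds with finite first homology, and show that their systoles can be made arbitrarily small. We first find arithmetic manifolds in which every immersed totally geodesic hypersurface is one-sided, and then inbreed them without creating cohomology.
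\end{abstract}

\maketitle

The \emph{systole} of a closed hyperbolic manifold is the length of its shortest closed geodesic. In dimension $3$, a small systole places no restriction on homology: the $1/j$-surgeries on a hyperbolic knot are homology spheres, and for large $j$ they are hyperbolic with systole tending to $0$. In dimensions $n\geq 4$, short geodesics come from the inbreeding construction of Agol \cite{Agol}, which was extended to all dimensions by Belolipetsky--Thomson \cite{BT} and Bergeron--Haglund--Wise \cite{BHW}, and combined with hybridization by Douba \cite{Douba}. Each of these constructions ends by doubling a manifold along a disconnected boundary, so the first Betti number $b_1$ of the output is positive.

Even with no condition on the systole, it is hard to make $b_1$ vanish in high dimensions. Millson \cite{Millson} used totally geodesic hypersurfaces to show that every arithmetic manifold of simplest type has a congruence cover with $b_1>0$, and the standard gluing constructions start from such covers. Bergeron and Clozel \cite{BC7} proved that $b_1=0$ for the congruence $7$-manifolds of triality type, and Chen \cite{Chen} found examples with $b_1=0$ in dimension $5$. We are not aware of an earlier closed orientable example in any other dimension $n\geq 4$, and in particular of one in dimension $4$.

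We prove that such manifolds exist in all dimensions, and that they can have short geodesics.

\begin{theorem}\label{main}
Let $n\geq 4$ and $\epsilon>0$. There is a closed orientable hyperbolic $n$-manifold with finite first homology and systole $<\epsilon$. More generally, for each integer $r\geq 0$ there is one with $b_1=r$ and systole $<\epsilon$.
\end{theorem}

These manifolds are obtained by cutting and doubling the arithmetic manifolds of the next theorem. For towers with $b_1=0$ in dimension $3$, see Calegari--Dunfield \cite{CD} and Boston--Ellenberg \cite{BE}.

\begin{theorem}\label{arith}
For each $n\geq 4$, there are torsion-free cocompact congruence lattices $\Gamma_1\supset\Gamma_2\supset\cdots$ of simplest type in $\mathrm{Isom}^+(\HH^n)$, with trivial intersection, such that for every $m$, all closed immersed totally geodesic hypersurfaces of $\Gamma_m\backslash\HH^n$ are one-sided and $b_1(\Gamma_m\backslash\HH^n)=0$.
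\end{theorem}

We use two deep results, both of which rest on Arthur's classification of automorphic representations. Let $k\subset\R$ be a totally real number field other than $\Q$. Let $f$ be a quadratic form on $V=k^{n+1}$, $n\geq 4$, of signature $(n,1)$ at the identity place and positive definite at the other real places. View $\HH^n$ as a sheet of $\{f=-1\}$ in $V\otimes_k\R$, and let $\SO'(V)$ be the subgroup of $\SO(V)$ preserving this sheet. By a \emph{congruence lattice} we mean an arithmetic subgroup of $\SO'(V)$ that contains all elements of $\SO'(V)$ in some principal congruence subgroup. Let $\Gamma$ be a torsion-free congruence lattice and $M=\Gamma\backslash\HH^n$.

\begin{enumerate}[label=(\Alph*)]
\item\label{BMM} (Bergeron--Millson--Moeglin \cite{BMM}.) If $\Gamma$ is a sufficiently deep principal congruence subgroup, then $H^1(M;\Q)$ is spanned by the Poincar\'e duals of closed immersed totally geodesic hypersurfaces. This is the case $j=1$ of their theorem, which covers all degrees $j<n/3$.
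\item\label{gap} (Bergeron--Clozel \cite{BC}.) There is $\lambda>0$, independent of $\Gamma$, such that every nonzero eigenvalue of the Hodge Laplacian on $1$-forms of $M$ is at least $\lambda$.
\end{enumerate}

Write $\langle\cdot,\cdot\rangle$ for the bilinear form with $\langle x,x\rangle=f(x)$, and $r_x$ for the reflection in $x^\perp$. The spinor norm $\theta$ is normalized so that $\theta(r_x)$ is the square class of $f(x)$. An element of $\SO(V)$ lies in $\SO'(V)$ exactly when its spinor norm is positive at the identity place. A vector $w\in V$ is \emph{spacelike} if $f(w)>0$ at that place. The closed immersed totally geodesic hypersurfaces of $M$ are the images of the hyperplanes $w^\perp$ for $w\in V$ spacelike. We say that a group \emph{reverses} $w$ if one of its elements sends $w$ to $-w$.

\begin{lemma}\label{vanish}
If a torsion-free congruence lattice $\Gamma$ reverses every spacelike vector of $V$, then $b_1(\Gamma\backslash\HH^n)=0$.
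\end{lemma}

\begin{proof}
Let $\Gamma_0$ be a deep principal congruence subgroup that is normal in $\Gamma$, and let $Y=\Gamma_0\backslash\HH^n$. A spacelike $w\in V$ co-orients $w^\perp$ and so defines a class $c(w)\in H^1(Y;\Q)$. We have $c(-w)=-c(w)$, and $\gamma\cdot c(w)=c(\gamma w)$ for $\gamma\in\Gamma$. Hence the average of $c(w)$ over $\Gamma/\Gamma_0$ equals its own negative, and vanishes. By \ref{BMM}, these averages span $H^1(Y;\Q)^{\Gamma/\Gamma_0}=H^1(\Gamma\backslash\HH^n;\Q)$.
\end{proof}

We will deduce the hypothesis of Lemma \ref{vanish} from its local analogues by strong approximation. The difficulty is to do so without introducing torsion. For even $n$, the obvious elements of determinant $1$ that reverse $w$ are the involutions $-r_x$ with $x\perp w$. We will perturb these at two primes above $2$, so that the involutions allowed at the first prime have a different trace from those allowed at the second.

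We now fix the field and the form. Let
\[
k=\Q\big(\cos(2\pi/7),\sqrt{17}\big),
\]
with ring of integers $\OO$. The prime $2$ is inert in $\Q(\cos(2\pi/7))$ and splits in $\Q(\sqrt{17})$. So $k$ has two primes $\p_1,\p_2$ above $2$, both unramified with residue field $\F_8$. Fix also a prime $\p_0$ above $7$; it has ramification index $3$. Choose $t\in 1+2\OO$ negative at the identity place and positive at the other real places. Let $S$ be the set of primes of $k$ dividing $2\cdot7\cdot17\cdot N_{k/\Q}(t)$.

Consider the quotient of the group of finite id\`eles of $k$ by the totally positive elements of $k$ and by $\prod_{\p\in S}k_\p^{\times2}\times\prod_{\p\notin S}\OO_\p^\times$. This is a finite group. By class field theory and Chebotarev's theorem, it is generated by finitely many primes outside $S$ that are inert in $k(\sqrt{-7})$, since a finite group is generated by the complement of any subgroup of index $2$. Let $q$ be the product of the distinct rational primes below these generators. As $k/\Q$ is Galois, every prime $\p\mid q$ lies outside $S$, has $q$ as a uniformizer, and is inert in $k(\sqrt{-7})$. By construction, the following holds.
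\begin{enumerate}[label=($*$)]
\item\label{star} Given $\theta_\p\in k_\p^\times$ for $\p\in S$, there is a totally positive $\theta_0\in k$ that lies in $\theta_\p k_\p^{\times2}$ for each $\p\in S$ and is a unit at each prime $\p\notin S$ not dividing $q$.
\end{enumerate}
Let $e_1,\dots,e_{n+1}$ be the standard basis of $V=k^{n+1}$, let $L=\OO^{n+1}$, and set
\[
f=x_1^2+2x_2^2+q(x_3^2+7x_4^2)+\sum_{i=5}^{n}x_i^2+tx_{n+1}^2 .
\]
We choose a compact open subgroup $K_\p<\SO(V_\p)$ for every prime $\p$. For $\p\notin S$, put $K_\p=\SO(L_\p)$.

\begin{lemma}\label{good}
Let $\p\notin S$ and $0\neq w\in V_\p$. The spinor norms of the reflections in $\Or(L_\p)$ that fix $w$ include both unit square classes if $\p\nmid q$, and at least three of the four square classes if $\p\mid q$.
\end{lemma}

\begin{proof}
Scale $w$ so that $\ell=\langle w,\cdot\rangle$ maps $L_\p$ onto $\OO_\p$. If $\p\nmid q$, then $L_\p\cap\ker\ell$ reduces to a hyperplane in a nondegenerate space of dimension at least $5$. It therefore represents both unit classes, and reflections in vectors of unit norm preserve $L_\p$.

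If $\p\mid q$, write $L_\p=L_0\perp L_1$, where $L_1$ is spanned by $e_3,e_4$. Then $L_0$ is unimodular of rank at least $3$, and $q^{-1}f$ is anisotropic modulo $\p$ on $L_1$. Besides the reflections in vectors of unit norm, $\Or(L_\p)$ contains $r_x$ whenever $x\in qL_0+L_1$ and $f(x)$ has valuation $1$.

Suppose $\ell(L_1)=\OO_\p$. Any vector of $L_0$ can be moved into $\ker\ell$ by adding a vector of $L_1$, which does not change its norm modulo $\p$. This gives both unit classes. A primitive vector of $L_1\cap\ker\ell$ gives a third class.

Suppose instead that $\ell(L_1)\subset q\OO_\p$. Any vector of $L_1$ can be moved into $\ker\ell$ by adding a vector of $qL_0$, which does not change its norm modulo $\p^2$. This gives both classes of odd valuation. The reduction of $L_0\cap\ker\ell$ is not totally isotropic, which gives a third class.
\end{proof}

The next lemma defines $K_{\p_1}$ and $K_{\p_2}$, and is the heart of the construction.

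\begin{lemma}\label{dyadic}
There are compact open subgroups $K_{\p_i}<\SO(V_{\p_i})$, $i=1,2$, each reversing every vector of $V_{\p_i}$, such that no nontrivial element of finite order of $\SO'(V)$ lies in both.
\end{lemma}

\begin{proof}
Let $\p$ be $\p_1$ or $\p_2$, and let $v$ be the valuation of $k_\p$ with $v(2)=1$. Since $-7$ is a square in $\Q_2$, the plane spanned by $e_3,e_4$ has a basis $e,e'$ of isotropic vectors with $\langle e,e'\rangle=1$. We use the basis $e,e',e_1,e_2,e_5,\dots,e_{n+1}$ of $V_\p$, with weights
\[
\nu(e)=-\tfrac14,\qquad \nu(e')=\tfrac14,\qquad \nu(e_2)=\tfrac12,\qquad \nu(e_1)=\nu(e_5)=\dots=\nu(e_{n+1})=0 .
\]
Extend $\nu$ to $V_\p$ by $\nu(\sum_z a_zz)=\min_z(v(a_z)+\nu(z))$, where $z$ runs over the basis. Then
\begin{equation}\label{compat}
v(\langle x,y\rangle)\geq\nu(x)+\nu(y)\qquad(x,y\in V_\p).
\end{equation}
Let $\mathfrak A$ be the ring of endomorphisms of $V_\p$ that do not decrease $\nu$, and $\mathfrak J$ the ideal of those that strictly increase it on nonzero vectors. Then $\mathfrak J^4\subset2\mathfrak A\subset\mathfrak J$, so an element of $\mathfrak A$ that is invertible modulo $\mathfrak J$ is invertible. The four weights are distinct modulo $\mathbb Z$. Hence reducing the four diagonal blocks modulo $2$ identifies $\mathfrak A/\mathfrak J$ with $\F_8^3\times\mathrm M_{n-2}(\F_8)$. Write $[x;a,b,c]$ for the diagonal element of $\mathfrak A/\mathfrak J$ with entry $x$ at $e$ and $e'$, entry $a$ at $e_1$, entry $b$ at $e_2$, and entry $c$ at $e_5,\dots,e_{n+1}$.

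The set $1+2\mathfrak A$ is a pro-$2$ group, and
\[
X(\gamma)=\tfrac12(\gamma-1)\bmod\mathfrak J
\]
is a homomorphism from it to the additive group of $\mathfrak A/\mathfrak J$. Note that $X(-1)=[1;1,1,1]$. We set
\[
K_\p=\{\gamma\in\SO(V_\p)\cap(1+2\mathfrak A): X(\gamma)\in D_\p\},
\]
where $D_\p$ is the following additive group. If $n$ is odd, $D_\p$ is generated by $[1;1,1,1]$. If $n$ is even, choose a basis $1,\xi,\eta$ of $\F_8$ over $\F_2$, and put
\begin{align*}
D_{\p_1}&=\big\langle\,[\xi;0,1,1],\ [\eta;1,0,1],\ [1;0,0,0]\,\big\rangle,\\
D_{\p_2}&=\big\langle\,[\xi;0,1,1],\ [\xi+1;1,0,1]\,\big\rangle\ \ni\ [1;1,1,0].
\end{align*}

We first rule out torsion. As $K_{\p_1}$ is pro-$2$, it suffices to consider an involution $\gamma\in\SO'(V)$ lying in both groups. Let $P=\frac12(1-\gamma)$ be the projection onto its $(-1)$-eigenspace. At either prime, $P\in\mathfrak A$ reduces to $X(\gamma)$, which is therefore a diagonal idempotent. Let $Q$ be the coordinate projection with the same reduction. Then $PQ+(1-P)(1-Q)$ is congruent to $1$ modulo $\mathfrak J$ and conjugates $Q$ to $P$. So $P$ and $X(\gamma)$ have the same rank, and in particular $X(\gamma)\neq0$. If $n$ is odd, this forces $\gamma=-1$, which is not in $\SO'(V)$. If $n$ is even, the only nonzero idempotent in $D_{\p_1}$ is $[1;0,0,0]$, of rank $2$, while the only one in $D_{\p_2}$ is $[1;1,1,0]$, of rank $4$. This is a contradiction.

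It remains to reverse a given nonzero $w\in V_\p$. For odd $n$ we have $-1\in K_\p$, so assume $n$ is even. Choose a basis vector $z_0$ minimizing $v(\langle w,z\rangle)-\nu(z)$. For each basis vector $z$ whose weight differs from that of $z_0$, put
\[
\tilde z=z-\frac{\langle w,z\rangle}{\langle w,z_0\rangle}\,z_0\in w^\perp .
\]
By minimality $\nu(\tilde z-z)\geq\nu(z)$, and the inequality is strict because the weights are distinct modulo $\mathbb Z$. These vectors provide two kinds of isometries in $1+2\mathfrak A$ that fix $w$.
\begin{enumerate}[label=(\roman*)]
\item Suppose $z=e_i$ and $\tilde z$ is defined. Then $v(f(z))=2\nu(z)$, and $v(f(\tilde z)-f(z))>2\nu(z)$ by \eqref{compat}. Using \eqref{compat} again, $r_{\tilde z}\in1+2\mathfrak A$, and $X(r_{\tilde z})$ is the coordinate projection onto $z$.
\item Suppose $z_0\notin\{e,e'\}$. For $a\in\OO_\p$ with residue $\bar a\neq1$, define
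\[
Z(y)=a\big(\langle y,\tilde e'\rangle\tilde e-\langle y,\tilde e\rangle\tilde e'\big).
\]
This operator is skew-adjoint, kills $w$, lies in $\mathfrak A$, and reduces to $[\bar a;0,0,0]$. Thus $1-Z$ is invertible in $\mathfrak A$, and the Cayley transform
\[
(1+Z)(1-Z)^{-1}=1+2Z(1-Z)^{-1}
\]
is an element of $\SO(V_\p)$ fixing $w$. Its image under $X$ is $[\bar a/(1+\bar a);0,0,0]$. In this way we obtain $[x;0,0,0]$ for every $x\in\F_8\setminus\{1\}$.
\end{enumerate}
There are now three cases. In each, we multiply $-1$ by an odd number of reflections from (i), and possibly by an element from (ii). The result has determinant $1$ and reverses $w$.
\begin{itemize}
\item If $z_0=e_2$, then $X(-r_{\tilde e_1})=[1;0,1,1]$. By (ii), we can change the first entry to any nonzero value, and so land in $D_\p$.
\item If $z_0$ has weight $0$, then $X(-r_{\tilde e_2})=[1;1,0,1]$, and we conclude in the same way.
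\item If $z_0\in\{e,e'\}$, then $\gamma=-r_{\tilde e_5}\cdots r_{\tilde e_{n+1}}$ satisfies $X(\gamma)=[1;1,1,0]\in D_{\p_2}$ and $X(\gamma r_{\tilde e_1}r_{\tilde e_2})=[1;0,0,0]\in D_{\p_1}$. \qedhere
\end{itemize}
\end{proof}

For each odd prime $\p\in S$, choose an anisotropic plane $\Pi_\p\subset V_\p$. For $\p=\p_0$ we take the span of $e_3,e_4$, which is anisotropic because $7$ has odd valuation at $\p_0$. Let $C_\p$ be the group of elements of $\SO(V_\p)$ that preserve $\Pi_\p$ and act on $\Pi_\p^\perp$ by $\pm1$. It is compact, and it reverses every $w\in V_\p$: use $-1$ if $n$ is odd, and $-r_x$ with $0\neq x\in\Pi_\p\cap w^\perp$ if $n$ is even. For $\p\neq\p_0$, let $K_\p$ be any compact open subgroup of $\SO(V_\p)$ containing $C_\p$.

At $\p_0$, let $C\supset C_{\p_0}$ be the compact group of elements of $\SO(V_{\p_0})$ that preserve $\Pi_{\p_0}$ and act on its orthogonal complement by $\pm1$ or $\pm r_{e_{n+1}}$. Fix a $C$-invariant lattice in $V_{\p_0}$. For $m\geq1$, let $U_m$ be the principal congruence subgroup of level $\p_0^m$ in the special orthogonal group of this lattice, and put $K_{\p_0}=CU_m$. This is the only local group that depends on $m$. Define
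\[
\Gamma_m=\{\gamma\in\SO'(V):\gamma\in K_\p\text{ for all }\p\}.
\]
These are nested cocompact congruence lattices. They preserve orientation, and they are torsion-free by Lemma \ref{dyadic}.

\begin{lemma}\label{global}
Let $u,u'\in V$ be spacelike. Suppose that $u$ is sent to $u'$ by an element of $K_\p$ for each $\p\in S$, and by an element of $\Or(L_\p)$ for each $\p\notin S$. Then $u'\in\Gamma_mu$.
\end{lemma}

\begin{proof}
For $\p\in S$, choose $h_\p\in K_\p$ with $h_\p u=u'$. Let $\theta_0$ be given by \ref{star} for the classes $\theta(h_\p)$. For $\p\notin S$, we can multiply the given element of $\Or(L_\p)$ by reflections from Lemma \ref{good} to obtain $h_\p\in K_\p$ with $h_\p u=u'$ and spinor norm $\theta_0$. Here we use that three square classes have ratios generating the group of all four, and that $\Or(L_\p)$ has unit spinor norms when $\p\nmid q$.

By Witt's theorem, some element of $\Or(V)$ sends $u$ to $u'$. The space $u^\perp$ has dimension at least $4$ and is indefinite at the identity place. By the Hasse--Minkowski theorem, it represents every element of $k$ that is positive at the other real places. After multiplying by one or two reflections fixing $u$, we thus obtain $g\in\SO(V)$ with $gu=u'$ and spinor norm $\theta_0$. As $\theta_0$ is totally positive, $g\in\SO'(V)$. For almost all $\p$ we have $g\in K_\p$, and there we replace $h_\p$ by $g$.

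Each $g^{-1}h_\p$ now lies in the kernel of the spinor norm on $\SO(u^\perp\otimes k_\p)$. Strong approximation for this kernel, which holds for indefinite spaces of dimension at least $3$ \cite[104:4]{OMeara}, gives $s\in\SO(u^\perp)$ of trivial spinor norm with $gs\in K_\p$ for all $\p$. Then $gs\in\Gamma_m$ sends $u$ to $u'$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{arith}]
For $\p\in S$ the group $K_\p$ reverses every vector, and for $\p\notin S$ we have $-1\in\Or(L_\p)$. By Lemma \ref{global}, the lattice $\Gamma_m$ reverses every spacelike vector of $V$. So all closed immersed totally geodesic hypersurfaces of $\Gamma_m\backslash\HH^n$ are one-sided, and $b_1(\Gamma_m\backslash\HH^n)=0$ by Lemma \ref{vanish}.

An element $\gamma\in\bigcap_m\Gamma_m$ lies in $C$, so $\gamma^2$ fixes the timelike vector $e_{n+1}$. Since $\Gamma_1$ is discrete and torsion-free, $\gamma=1$.
\end{proof}

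To inbreed these manifolds, we must know that cutting them does not create cohomology. The argument below plays a spectral gap against a nearly harmonic Thom form, an idea we take from Bergeron's work on Lefschetz properties \cite{Bergeron}. In our situation the hypersurface passes very close to itself, so it has no wide collar. We get around this by showing that harmonic forms on it cannot concentrate near the close encounters.

\begin{lemma}\label{cut}
Fix $n\geq4$, $\lambda>0$, an integer $J$, and a finite set $\Delta\subset(0,\infty)$. There is $R>0$ with the following property. Let $M=\Gamma\backslash\HH^n$ be a closed orientable manifold on which all eigenvalues of the Laplacian on $1$-forms are at least $\lambda$. Let $\mathcal W$ be a $\Gamma$-invariant family of hyperplanes, partitioned into at most $J$ classes. Suppose that any two distinct members of $\mathcal W$ either are at distance $>R$, or belong to different classes and are at a distance in $\Delta$. Then the image $\Sigma$ of $\bigcup\mathcal W$ in $M$ is a closed embedded hypersurface, and $H^1(M\setminus\Sigma;\R)=0$.
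\end{lemma}

\begin{proof}
We choose the constants first. Since $n\geq4$, the function $\cosh^{3-n}$ is integrable on $\R$. So there are $T>0$ and a smooth even cutoff function $\chi\geq0$, supported in $(-T,T)$, such that
\[
A=\int_\R\chi^2\cosh^{3-n}\quad\text{and}\quad B=\int_\R(\chi')^2\cosh^{3-n}\quad\text{satisfy}\quad 2JB<\lambda A .
\]
If hyperplanes $W,W'$ are at a distance in $\Delta$, call the endpoint on $W$ of their common perpendicular the \emph{foot} of $(W,W')$. The closed $T$-neighborhoods of $W$ and $W'$ have compact intersection. So there is $d>0$, depending only on $T$ and $\Delta$, such that this intersection projects orthogonally into the ball of radius $d$ in $W$ about the foot.

Next, there is $\rho>d$ such that every closed and coclosed $1$-form $\alpha$ on the ball $B_\rho\subset\HH^{n-1}$ satisfies
\begin{equation}\label{spread}
\int_{B_d}|\alpha|^2\leq\frac1{2J}\int_{B_\rho}|\alpha|^2 .
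\end{equation}
Otherwise, normalizing counterexamples on $B_d$, letting $\rho\to\infty$ and using elliptic estimates, we would obtain a nonzero square-integrable harmonic $1$-form on $\HH^{n-1}$. There is none, as $n-1\geq3$ \cite{Dodziuk}. We take $R>2T+2\rho+2\max\Delta$.

The members of $\mathcal W$ are uniformly separated, so $\Sigma$ is closed and embedded. Let $\mathcal L$ be the flat real line bundle of co-orientations of $\Sigma$. The exact sequence of the pair $(M,M\setminus\Sigma)$ and the Thom isomorphism give
\[
0=H^1(M;\R)\longrightarrow H^1(M\setminus\Sigma;\R)\longrightarrow H^1(\Sigma;\mathcal L)\longrightarrow H^2(M;\R).
\]
We must show that the last map is injective. Let $\alpha\neq0$ be a harmonic $\mathcal L$-valued $1$-form on $\Sigma$. For a co-oriented $W\in\mathcal W$, let $\alpha_W$ be the lift of $\alpha$ to $W$. Write $\HH^n=W\times\R$, with metric $\cosh^2(s)g_W+ds^2$, and put
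\[
\omega_W=\chi(s)\cosh^{3-n}(s)\,ds\wedge\alpha_W,\qquad \omega=\sum_{W\in\mathcal W}\omega_W .
\]
The form $\omega_W$ is closed and does not depend on the co-orientation, so $\omega$ descends to a closed $2$-form on $M$. Replacing $\chi\cosh^{3-n}$ by a narrow even bump function with the same integral changes $\omega$ by an exact form. Hence $\omega$ represents a nonzero multiple of the image of $[\alpha]$ in $H^2(M;\R)$.

We have $*\omega_W=\pm\chi(s)*_W\alpha_W$, and $\alpha_W$ is coclosed. It follows that over any region $E\subset W$,
\[
\int_{E\times\R}|\omega_W|^2=A\int_E|\alpha_W|^2,\qquad \int_{E\times\R}|d^*\omega_W|^2=B\int_E|\alpha_W|^2 .
\]
Each point of $\HH^n$ is within $T$ of at most one member of each class. By the Cauchy--Schwarz inequality,
\begin{equation}\label{upper}
\|d^*\omega\|^2\leq JB\|\alpha\|^2 .
\end{equation}

Let $Z\subset\Sigma$ be the image of the union of the balls of radius $d$ about all feet. A point of $W$ is within $\rho$ of the feet of at most $J$ pairs $(W,W')$, since two such $W'$ in one class would be at distance $<R$. Summing \eqref{spread} over the $\Gamma$-orbits of pairs therefore gives $\int_Z|\alpha|^2\leq\frac12\|\alpha\|^2$. Over $\Sigma\setminus Z$, the normal tube of radius $T$ is embedded in $M$, and only one summand of $\omega$ contributes on it. Thus
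\begin{equation}\label{lower}
\|\omega\|^2\geq\tfrac12A\|\alpha\|^2 .
\end{equation}

If $\omega$ were exact, we could write $\omega=d\beta$ with $\beta$ coclosed. The eigenvalue bound would then give
\[
\|d^*\omega\|^2=\|d^*d\beta\|^2\geq\lambda\|d\beta\|^2=\lambda\|\omega\|^2 .
\]
With \eqref{upper} and \eqref{lower}, this contradicts $2JB<\lambda A$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
For $s\in k$, consider the unit vector
\[
v(s)=\frac{1-ts^2}{1+ts^2}\,e_1+\frac{2s}{1+ts^2}\,e_{n+1}.
\]
We have $v(0)=e_1$ and $r_{e_{n+1}}v(s)=r_{e_1}r_{v(s)}v(s)=v(-s)$. By weak approximation, choose $s_0,\dots,s_r\in k$, positive, distinct and small at the identity place, with $s_0$ also small at the primes of $S$. Let $\mathcal V=\{v(\pm s_i):0\leq i\leq r\}$. The $2r+2$ hyperplanes $x^\perp$, $x\in\mathcal V$, are distinct and orthogonal to a common geodesic, so they are pairwise ultraparallel. Let $\Delta$ be the set of distances between distinct ones. We take $s_0$ so small that $v(s_0)^\perp$ and $v(-s_0)^\perp$ are at distance $<\epsilon/2$, and that $r_{e_1}r_{v(s_0)}\in K_\p$ for all $\p\in S\setminus\{\p_0\}$.

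The element $r_{e_3}r_{e_{n+1}}\in C$ sends $v(s_0)$ to $v(-s_0)$, and $r_{e_{n+1}}\in\Or(L_\p)$ for all $\p\notin S$. So Lemma \ref{global} gives $v(-s_0)\in\Gamma_mv(s_0)$ for every $m$.

Let $\mathcal W$ be the union of the $\Gamma_m$-orbits of the hyperplanes $v(s_i)^\perp$, $0\leq i\leq r$. Let $R$ be given by Lemma \ref{cut} for $\lambda$ as in \ref{gap}, $J=2r+2$, and $\Delta$. We check that the lemma applies for large $m$, by a congruence argument of the kind used in \cite{BT}.

The $C$-orbit of $v(s_i)$ is contained in $\{\pm v(s_i),\pm v(-s_i)\}$. Hence each unit normal to a member of $\mathcal W$ is $\p_0$-adically close to $\pm x$ for some $x\in\mathcal V$, uniformly as $m\to\infty$. For large $m$, this $x$ is unique. It divides $\mathcal W$ into $J$ classes, and shows that the $r+1$ orbits are distinct.

All these normals lie in an $\OO$-lattice that does not depend on $m$. Their inner products therefore lie in a fixed fractional ideal, and have absolute value at most $1$ at the nonidentity places. Only finitely many such numbers have absolute value at most $\cosh R$ at the identity place. Now let $u,u'$ be unit normals to members of $\mathcal W$ at distance at most $R$, in the classes of $x,x'\in\mathcal V$. Then $\langle u,u'\rangle$ belongs to this finite set and is $\p_0$-adically close to $\pm\langle x,x'\rangle$, so it equals $\pm\langle x,x'\rangle$ once $m$ is large. If $x\neq x'$, the distance between the two hyperplanes is in $\Delta$. If $x=x'$, then $f(u\mp u')=0$, and the hyperplanes coincide because $f$ is anisotropic.

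Fix such an $m$, and let $M=\Gamma_m\backslash\HH^n$. By Theorem \ref{arith}, zero is not an eigenvalue of the Laplacian on $1$-forms of $M$, so by \ref{gap} all eigenvalues are at least $\lambda$. Let $N$ be the compact orientable manifold with totally geodesic boundary obtained by cutting $M$ along the image $\Sigma$ of $\mathcal W$. Lemma \ref{cut} gives $H^1(N;\R)=0$. The hypersurface $\Sigma$ has $r+1$ components, all one-sided, so $N$ is connected and has exactly $r+1$ boundary components. The double $DN$ is a closed orientable hyperbolic manifold, and the Mayer--Vietoris sequence gives
\[
H^1(DN;\R)\cong\operatorname{coker}\big(H^0(N;\R)^2\to H^0(\partial N;\R)\big)\cong\R^r .
\]

Finally, $\mathcal W$ contains $v(s_0)^\perp$ and $v(-s_0)^\perp$. Two consecutive members of $\mathcal W$ along their common perpendicular bound a common complementary region and are at distance $<\epsilon/2$. So $N$ contains a geodesic arc of length $<\epsilon/2$ that is orthogonal to $\partial N$ at both ends. Its double is a closed geodesic of length $<\epsilon$ in $DN$.
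\end{proof}

\begin{remark}
The holonomy of $DN$ lies in the group generated by $\Gamma_m$ and reflections in $k$-rational hyperplanes. So $DN$ is quasi-arithmetic over $k$, like the inbred manifolds considered by Thomson \cite{Thomson} and unlike the hybrids of \cite{Douba}. Arithmetic $n$-manifolds over a fixed field have systole bounded away from $0$ (see \cite[Remark~2]{Douba}), so $DN$ is nonarithmetic for small $\epsilon$. By Margulis's commensurator theorem, all manifolds in a nonarithmetic commensurability class cover one orbifold. For each $n\geq4$ and $r\geq0$, the manifolds of Theorem \ref{main} therefore fall into infinitely many commensurability classes.
\end{remark}

\begin{remark}
The argument controls only rational cohomology in degree $1$, and by duality in degree $n-1$. It gives no information on the order of the finite group $H_1(DN;\mathbb Z)$ when $r=0$, and we do not claim that any of these manifolds is a rational homology sphere.
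\end{remark}

\end{document}
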